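\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\ii}{\mathrm i}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Exact minimax rates for testing positivity, monotonicity and convexity through an adversarial game}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the minimax rate for testing whether a H\"older signal in Gaussian white noise is non-negative, non-decreasing or convex, against alternatives separated in $L_r$ with $1\le r<\infty$. Juditsky and Nemirovski (2002) located this rate up to a power of $\log n$. When the smoothness $s$ is at least the order of the constrained derivative, the rate is $(\log n/n)^{s/(2s+1)}(\log n)^{-2}$. The test can be described through a game in which the investigator combines nonlinear scores while nature chooses the distribution of the effects. The same construction gives the minimax rate $(\log n/n)^{s/(2s+1)}(\log n)^{-1}$ for estimating the distance to the non-negative functions, and for estimating the $L_r$ norm when $r$ is not an even integer. This closes the gap left for H\"older classes by Lepski, Nemirovski and Spokoiny (1999).
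\end{abstract}

\section{On Shape and Resolution}

A scientific theory often predicts the shape of an effect while saying nothing of its size: the treatment harms no one, the response rises with the dose, returns diminish. Each prediction is a continuum of one-sided hypotheses. An investigator who hopes to refute it faces a null hypothesis nearly as rich as the alternative, since a curve of the predicted shape may come close to violating the prediction in many places at once. How large must a violation be before she can detect it?

She could estimate the curve and measure how far the estimate lies from the predicted shape. Juditsky and Nemirovski (2002) showed that no procedure improves on this by more than a power of the logarithm of the sample size. That power is therefore the entire difference between checking a shape and recovering a curve. To our knowledge it has remained unknown, as has the corresponding power in the older problem of estimating the $L_1$ norm of a H\"older signal (Lepski et al., 1999).

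We determine both. As in Cohen, Olson and Fogarty (2020), a multivariate one-sided test can be viewed as a game, in which the investigator's choice of a linear combination of statistics answers nature's choice of a distribution. With nonlinear scores as the statistics, the game has explicit near-optimal strategies for both players. The main work is to show that the investigator can play her strategy at scales finer than the data resolve, and that local violations add up to a global one with only a constant loss.

\section{Shape Restrictions in White Noise}
\subsection{A smooth signal and three cones}

We observe
\[
dY(t)=f(t)\,dt+n^{-1/2}\,dW(t)\qquad(0\le t\le1),
\]
where $W$ is a Brownian motion, and write $Y(u)=\int u\,dY$. Fix $s,R>0$ and let $p=\lceil s\rceil-1$. The signal lies in the H\"older class $\cH$ of functions for which $f,\dots,f^{(p)}$ are bounded by $R$ and $|f^{(p)}(t)-f^{(p)}(t')|\le R|t-t'|^{s-p}$.

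Let $\cM_0,\cM_1,\cM_2$ be the cones of non-negative, non-decreasing and convex functions, so that $\cM_k$ constrains the sign of the $k$th derivative. Fix $1\le r<\infty$ and put $\Phi_k(f)=\inf_{g\in\cM_k}\|f-g\|_r$. The minimax testing risk at separation $\epsilon$ is
\[
\mathcal R_n(\epsilon)=\inf_\phi\Big\{\sup_{f\in\cH\cap\cM_k}E_f\phi+\sup_{f\in\cH:\ \Phi_k(f)\ge\epsilon}E_f(1-\phi)\Big\},
\]
the infimum being over all tests. Throughout we assume $s\ge k$, and write $x_-=\max(-x,0)$,
\[
\ell=\log n,\qquad A=(\ell/n)^{s/(2s+1)}.
\]
The quantity $A$ is the rate for estimating $f$ in the supremum norm. Positive constants $c,C$ may change from line to line and depend only on $s,R,r,k$ unless stated otherwise. We take $n$ large.

\subsection{The logarithmic gap}

Lepski et al.\ (1999) estimate $\|f\|_1$ over $\cH$ at rate $(n\log n)^{-s/(2s+1)}$, and give a lower bound that is smaller by a power of $\log n$. They introduce the pairing of unbiased estimates of polynomials with moment-matching priors, developed further by Cai and Low (2011). Han et al.\ (2020) show that $(n\log n)^{-s/(2s+1)}$ is the exact rate for non-even $L_r$ norms over Besov balls with a finite integrability index. Their least favourable signals have rare large coefficients, which a H\"older condition excludes.

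Juditsky and Nemirovski (2002) prove that testing $\cM_k$ and estimating $\Phi_k$ both have rate $n^{-s/(2s+1)}$ up to logarithmic factors, and gain a logarithmic factor over the plug-in estimate of $\Phi_0$. For the orthant in $\mathbb R^d$, Blanchard et al.\ (2018) find Euclidean separation $d^{1/2}$, again up to logarithmic factors. The multiscale tests of D\"umbgen and Spokoiny (2001) are optimal for distances of supremum type, where one local violation suffices. The general geometric lower bounds of Wei et al.\ (2019) and Abdalla et al.\ (2026) compare a mixture with a single null distribution, whereas here a mixture is needed under the null as well.

\section{One-Sided Testing Through a Two-Person Game}
\subsection{Linear combinations of scores}

In the game of Cohen et al.\ (2020), nature chooses treatment assignment probabilities, the investigator chooses weights for several statistics, and the payoff is the squared positive part of the standardized deviate. The game below has a payoff of the same form but differs in what the players choose.

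Consider one observation $X\sim N(\theta,1)$. The statistics are the monic Hermite polynomials $T_j(X)$ $(j\ge1)$. They satisfy $ET_j=\theta^j$, and their covariance at $\theta=0$ is $\Sigma=\mathrm{diag}(j!)$. Nature chooses compactly supported laws $\varrho_0$ and $\varrho_1$ for $\theta$, with moment sequences $\mu(\varrho_0)$ and $\mu(\varrho_1)$. Optimizing over finitely supported weights $\lambda\neq0$ gives
\begin{equation}\label{game}
\cV(\varrho_0,\varrho_1)=\sup_\lambda\frac{\max[0,\lambda^T\{\mu(\varrho_1)-\mu(\varrho_0)\}]^2}{\lambda^T\Sigma\lambda}
=\sum_{j\ge1}\frac{\{\mu(\varrho_1)_j-\mu(\varrho_0)_j\}^2}{j!}.
\end{equation}
Nature minimizes this convex function subject to $\varrho_0([0,\infty))=1$ and $\int\theta_-^r\,d\varrho_1\ge\delta^r$. Call the infimum $\cV^*_\delta$.

\begin{proposition}\label{prop:game}
For small $\delta$, $\exp(-C\delta^{-2/3})\le\cV^*_\delta\le\exp(-c\delta^{-2/3})$.
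\end{proposition}

All proofs are in the Supplementary Material. The investigator's weights are the Taylor coefficients of the entire function $Q_\eta(x)=\cos\{(x/\eta)^{1/2}\}$, with $\eta$ of order $\delta$. Because $Q_\eta$ is a hyperbolic cosine on the negative half-line,
\begin{equation}\label{cos}
Q_\eta(x)\le1\quad(x\ge0),\qquad Q_\eta(x)+1\ge c_r(x_-/\eta)^r\quad(x\in\mathbb R)
\end{equation}
for some $c_r>0$. She does not need to approximate $x_-^r$, and may overshoot it by any amount. Wu and Yang (2019) make related use of the growth of Chebyshev polynomials outside an interval.

\subsection{Coherent combinations of local contrasts}

Let $B\ge3$ be odd. At level $j$, divide $[0,1]$ into cells of length $h_j=B^{-j}$, and let $x^{(j)}$ be the vector of cell averages of $f$. With $\Delta$ the forward difference, the \emph{contrasts} at level $j$ are the $B^j-k$ entries of $\Delta^kx^{(j)}$. Each has the form $\ip fu$, with $u$ supported on $k+1$ adjacent cells, and is non-negative when $f\in\cM_k$. The violation at level $j$ is
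\[
V_j=h_j^{1/r}\,\|(\Delta^kx^{(j)})_-\|_r .
\]

For positivity, $\Phi_0(f)\le V_j+Ch_j^{\min(s,1)}$. For the other two cones a slow drift can produce a large distance from small contrasts, so one level is not enough. By duality, the distance is the investigator's best payoff over non-negative combinations of contrasts, the coherent combinations of Cohen et al.\ (2020). Splitting her optimal combination into coherent pieces, one for each level, gives the following bound.

\begin{proposition}\label{prop:cone}
Let $k\in\{1,2\}$ and $1\le J<K$. For every $f\in\cH$,
\[
\Phi_k(f)\le C\Big(\sum_{j=1}^K1200^{|j-J|}\,V_j+h_K\Big),
\]
where $C$ depends only on $B$ and $R$.
\end{proposition}

The number $1200$ does not depend on $B$. For large $B$ the weights therefore grow more slowly than the detectable violations shrink.

\section{Scores Below the Resolution of the Data}
\subsection{Splitting a contrast into layers}

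Fix the smallest odd $B\ge\max(1200^4,4^{1/s})$. Let $J$ be the first level with $h_J\le(\ell/n)^{1/(2s+1)}$, let $K$ be the first with $h_K\le1/n$, and put $H=h_J$. Then
\[
H^s\asymp A\asymp\{\ell/(nH)\}^{1/2}.
\]
For $k\ge1$ we use the levels $1,\dots,K$ and set $a_j=C_1AB^{-|j-J|/2}$. For $k=0$ we use only level $K$ and set $a_K=C_1A$.

A contrast at a level finer than $J$ is very noisy, but smoothness makes its noisiest parts small.

\begin{lemma}\label{lem:layers}
If $C_1$ is large enough, every contrast function $u$ at a level $j$ in use is a finite sum $u=\sum_{m\ge0}u_m$ such that, with $a=a_j$,
\begin{equation}\label{layers}
n^{-1/2}\|u_m\|_2\le\frac{aB^{3m}}{2\ell^{1/2}}\quad(m\ge0),\qquad
\sum_{m\ge1}2^m|\ip f{u_m}|\le a\quad(f\in\cH).
\end{equation}
The layers $u_m$ do not depend on $f$, and are supported in a common interval of length at most $3\max(h_j,H)$. If $j\le J$ then $u_0=u$.
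\end{lemma}

We call $Y(u_0)$ the \emph{pilot} for the contrast.

\subsection{Extrapolated scores}

We wish to estimate $Q(\ip fu)$ for an entire function $Q$ of at most exponential type. For complex $z$ let $u_z=\sum_mz^mu_m$. For small $|z|$ the noise in $Y(u_z)$ is mild. For $|z|\le2$ the signal $\ip f{u_z}$ stays within $a$ of $\ip f{u_0}$. We therefore estimate $Q(\ip f{u_z})$ on a small circle, and continue the estimate to $z=1$ through a truncated Taylor series.

Let $\varepsilon=1/(2B^3)$, $0<\gamma\le1$ and $N=\lceil5\gamma\ell\rceil$. With $W'$ an independent Brownian motion, define
\begin{equation}\label{score}
\widehat Q(u)=\mathrm{Re}\,\frac1{2\pi\ii}\oint_{|z|=\varepsilon}
E\big[Q\{Y(u_z)+\ii n^{-1/2}W'(u_z)\}\mid Y\big]\sum_{j=0}^Nz^{-j-1}\,dz .
\end{equation}
Adding imaginary noise to remove bias is a device of Lepski et al.\ (1999). Truncating a Taylor series according to the sizes of its variables is familiar from parametric approximation (Cohen, DeVore and Schwab, 2011).

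\begin{proposition}\label{prop:score}
Suppose that \eqref{layers} holds and that $Q$ is entire and real on $\mathbb R$. Suppose also that, with $\theta_0=\ip f{u_0}$,
\begin{equation}\label{growth}
|Q(\theta_0+y)|\le M\exp\{\gamma\ell(1+|y|/a)\}\qquad(y\in\mathbb C).
\end{equation}
Then, with $C$ and $C_0$ depending only on $B$,
\[
|E\widehat Q(u)-Q(\ip fu)|\le Mn^{-\gamma},\qquad E\widehat Q(u)^2\le CM^2n^{C_0\gamma}.
\]
\end{proposition}

From now on we fix $\gamma$ with $C_0\gamma\le1/(8s+4)$. Averaging over many disjoint intervals then removes the variance.

\subsection{The test}\label{sec:test}

At level $j$ take the score $Q_j(x)=\cos\{(\gamma\ell/2)(x/a_j)^{1/2}\}$. The test rejects $\cM_k$ if either of the following occurs.
\begin{enumerate}
\item[(i)] At some level $j$ in use, some pilot is less than $-2a_j$.
\item[(ii)] At some level $j\ge J/2$ in use, the average of $\widehat Q_j(u)$ over the contrasts exceeds $2$.
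\end{enumerate}
The test does not depend on $r$.

\section{Minimax Rates}
\subsection{Testing the shape}

\begin{theorem}\label{thm:test}
Let $k\in\{0,1,2\}$, $s>0$, $s\ge k$ and $1\le r<\infty$. There are $0<c<C<\infty$ such that, with
\[
\epsilon_n=\Big(\frac{\log n}n\Big)^{s/(2s+1)}\frac1{(\log n)^2},
\]
we have $\mathcal R_n(c\epsilon_n)\to1$ and $\mathcal R_n(C\epsilon_n)\to0$. The test of \S\ref{sec:test} attains the second limit.
\end{theorem}

The lower bound follows the moment-matching scheme of Juditsky and Nemirovski (2002), with priors that also serve as nature's strategies in the game. The principal new element is the matching upper bound. The argument also covers finitely many one-sided hypotheses.

\begin{corollary}\label{cor}
Let $X\sim N(\theta,I_d)$ and $1\le r<\infty$. The minimax separation for testing $\theta\ge0$ against $\|\theta_-\|_r\ge\epsilon$ is of order $d^{1/r}(\log d)^{-3/2}$.
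\end{corollary}

For $r=2$ this closes the gap in Blanchard et al.\ (2018), to whom the lower bound is essentially due. The chi-bar-squared test needs $\epsilon$ of order $d^{1/2}$, as is seen by placing one coordinate at $-\epsilon$ and the others far inside the null.

\subsection{Estimating the size of a violation}

An estimate must be accurate from both sides, so its score may not overshoot. This costs exactly one factor of $\log n$.

\begin{theorem}\label{thm:est}
Let $s>0$. Let $\Psi(f)=\|f_-\|_r=\Phi_0(f)$ with $1\le r<\infty$, or let $\Psi(f)=\|f\|_r$ with $1\le r<\infty$ not an even integer. Then
\[
\inf_{\widehat\Psi}\,\sup_{f\in\cH}E_f|\widehat\Psi-\Psi(f)|\asymp\Big(\frac{\log n}n\Big)^{s/(2s+1)}\frac1{\log n}.
\]
\end{theorem}

This rate is smaller than $(n\log n)^{-s/(2s+1)}$ by the factor $(\log n)^{-1/(2s+1)}$. The upper bound of Lepski et al.\ (1999) is therefore not sharp, and the Besov rate of Han et al.\ (2020) does not extend to H\"older classes.

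\section{Discussion}

Three tasks have rates that differ by successive factors of $\log n$. The signal can be recovered uniformly to within $A$, its distance from positivity can be estimated to within $A/\log n$, and a failure of positivity can be detected at distance $A/(\log n)^2$.

We have not treated $s<k$, adaptation to unknown $s$ and $R$, or estimation of $\Phi_1$ and $\Phi_2$. For the last of these Proposition \ref{prop:cone} is not enough, since it controls the distance only up to a constant factor. Our constants were chosen to keep the proofs short, and the test is not intended for use at realistic sample sizes.

\section*{References}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{2pt}

Abdalla, P., Paouris, G. and Vershynin, R. (2026). On the geometry of Gaussian mean shift detection. arXiv:2611.14264.

Blanchard, G., Carpentier, A. and Gutzeit, M. (2018). Minimax Euclidean separation rates for testing convex hypotheses in $\mathbb R^d$. \emph{Electron. J. Statist.} 12, 3713--3735.

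Cai, T. T. and Low, M. G. (2011). Testing composite hypotheses, Hermite polynomials and optimal estimation of a nonsmooth functional. \emph{Ann. Statist.} 39, 1012--1041.

Cohen, A., DeVore, R. and Schwab, C. (2011). Analytic regularity and polynomial approximation of parametric and stochastic elliptic PDEs. \emph{Anal. Appl.} 9, 11--47.

Cohen, P. L., Olson, M. A. and Fogarty, C. B. (2020). Multivariate one-sided testing in matched observational studies as an adversarial game. \emph{Biometrika} 107, 809--825. arXiv:1812.07728.

D\"umbgen, L. and Spokoiny, V. G. (2001). Multiscale testing of qualitative hypotheses. \emph{Ann. Statist.} 29, 124--152.

Han, Y., Jiao, J. and Mukherjee, R. (2020). On estimation of $L_r$-norms in Gaussian white noise models. \emph{Probab. Theory Related Fields} 177, 1243--1294.

Juditsky, A. and Nemirovski, A. (2002). On nonparametric tests of positivity/monotonicity/convexity. \emph{Ann. Statist.} 30, 498--527.

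Lepski, O., Nemirovski, A. and Spokoiny, V. (1999). On estimation of the $L_r$ norm of a regression function. \emph{Probab. Theory Related Fields} 113, 221--253.

Wei, Y., Wainwright, M. J. and Guntuboyina, A. (2019). The geometry of hypothesis testing over convex cones: generalized likelihood ratio tests and minimax radii. \emph{Ann. Statist.} 47, 994--1024.

Wu, Y. and Yang, P. (2019). Chebyshev polynomials, moment matching, and optimal estimation of the unseen. \emph{Ann. Statist.} 47, 857--883.
\par}

\begin{center}\Large Supplementary Materials\end{center}

\section{Proof of Main Results}
\subsection{Proposition \ref{prop:game}}

We first construct nature's strategies. Here and below, $G(x)$ is $x_-^r$ or $|x|^r$ according to the choice of $\Psi$ in Theorem \ref{thm:est}.

\begin{lemma}\label{lem:priors}
For large $L$, each of the following holds for some pair of laws $\nu_0,\nu_1$ on $[-1,1]$ with equal moments up to order $L$.
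\begin{enumerate}
\item[(a)] $\nu_0([0,1])=1$ and $\nu_1(\{-L^{-2}\})\ge c$.
\item[(b)] $\int G\,d\nu_0$ and $\int G\,d\nu_1$ are at most $CL^{-r}$ and differ by at least $cL^{-r}$.
\end{enumerate}
In either case, if $\alpha^2\le L/8$, then the images $\varrho_0,\varrho_1$ of $\nu_0,\nu_1$ under $x\mapsto\alpha x$ satisfy $\cV(\varrho_0,\varrho_1)\le4e^{-L}$.
\end{lemma}

\begin{proof}
Let $\chi$ be a fixed polynomial of degree $m\ge1$ with simple real roots, none of them the square of an integer. Put
\[
\omega_0(y)=y\prod_{j=1}^L(1-y/j^2),\qquad\omega=\chi\omega_0,
\]
and let $\tau$ place mass $1/\omega'(y)$ at each root $y$ of $\omega$. This signed measure is a multiple of a divided difference, so it annihilates polynomials of degree at most $L$. We have $\omega_0'(0)=1$ and
\[
|\omega_0'(j^2)|=\frac{(L+j)!\,(L-j)!}{2\,(L!)^2}\ge\frac12 ,
\]
so $|\tau(\{j^2\})|\le C(1+j)^{-2m}$. Since $\omega_0(y)\to y^{1/2}\sin(\pi y^{1/2})/\pi$ as $L\to\infty$, the masses at the roots of $\chi$ have finite nonzero limits.

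For (a), take $\chi(y)=y+1$ and rescale by $L^{-2}$. The positive and negative parts of $\tau$ have equal and bounded mass. Normalize them, and let $\nu_1$ be the one containing the atom at $-L^{-2}$.

For (b), take $\chi(y)=\prod_{i=1}^m\{y-(i-1/2)^2\}$ with $2m>r+2$. Fix a non-integer $\beta>0$. Integrating $y^\beta/\omega(y)$ around the negative half-line gives, for large $L$,
\[
\Big|\int y^\beta\,d\tau\Big|=\frac{|\sin\pi\beta|}\pi\int_0^\infty\frac{t^\beta\,dt}{|\omega(-t)|}\ge c,
\]
because $|\omega_0(-t)|\le te^{2t}$. Form $\sigma_0$ by splitting the mass of $\tau$ at $y$ equally between $\pm y^{1/2}/L$. It annihilates polynomials of degree at most $2L+1$, and
\[
\int(1+L|x|)^{r+1}\,d|\sigma_0|\le C,\qquad\Big|\int|x|^{2\beta}\,d\sigma_0\Big|\ge cL^{-2\beta}.
\]
If $r$ is not even, take $\sigma=\sigma_0$ and $\beta=r/2$. If $r$ is even, so that $G(x)=x_-^r$, take $d\sigma=Lx\,d\sigma_0$ and $\beta=(r+1)/2$. By symmetry, in both cases $|\int G\,d\sigma|\ge cL^{-r}$. Also $\int(1+L|x|)^r\,d|\sigma|\le C$, and $\sigma$ annihilates polynomials of degree at most $L$. Divide the positive and negative parts of $\sigma$ by this $C$, and complete each to a probability measure with an atom at zero.

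Finally, $\cV\le4\sum_{j>L}\alpha^{2j}/j!\le4\sum_{j>L}(e/8)^j\le4e^{-L}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:game}]
Use (a) with $\alpha^2=L/8$. Then $\int\theta_-^r\,d\varrho_1\ge cL^{-3r/2}$, and taking $L$ to be a small multiple of $\delta^{-2/3}$ gives the upper bound.

For the lower bound, let $\eta=\delta(c_r/3)^{1/r}$ and $\lambda_j=(-1/\eta)^j/(2j)!$. By \eqref{cos}, any feasible pair has $\int Q_\eta\,d\varrho_1\ge2$ and $\int Q_\eta\,d\varrho_0\le1$. Hence $\lambda^T\{\mu(\varrho_1)-\mu(\varrho_0)\}\ge1$. Moreover
\[
\lambda^T\Sigma\lambda\le\sum_j\frac{\eta^{-2j}}{(j!)^3}\le\exp(3\eta^{-2/3}).
\]
Both series converge, so the same bound on \eqref{game} follows from finite truncations of $\lambda$.
\end{proof}

\subsection{Proposition \ref{prop:cone}}

Let $q$ be the exponent conjugate to $r$. Norms of sequences are unnormalized. For odd $b\ge3$, let $w_i$ be the coefficient of $z^i$ in $b^{-k}(1+z+\dots+z^{b-1})^{k+1}$, and define
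\[
(P\mu)_i=\sum_mw_{i-bm}\mu_m,\qquad i_m=bm+(k+1)(b-1)/2 .
\]
The weights $w_i$ sum to $b$, and $w_{i-bm}\ne0$ implies $|i-i_m|<3b/2$. Their generating polynomial has zeros of order at least two at the $b$th roots of unity other than $1$. Therefore
\begin{equation}\label{repro}
\sum_mw_{i-bm}=1,\qquad\sum_mw_{i-bm}\,i_m=i.
\end{equation}
If $x'$ consists of the averages of $x$ over consecutive blocks of length $b$, multiplying generating functions gives
\begin{equation}\label{refine}
\ip{P\mu}{\Delta^kx}=b^{1-k}\ip\mu{\Delta^kx'},\qquad
\|\Delta^kP\mu\|_q=b^{1/q-k}\|\Delta^k\mu\|_q .
\end{equation}

The next lemma is a discrete form of one-sided spline approximation.

\begin{lemma}\label{lem:spline}
Let $k\in\{1,2\}$, and let $\lambda\ge0$ be finitely supported on $\mathbb Z$. There is $\mu\ge0$ with $P\mu\le\lambda$ and
\[
\|\lambda-P\mu\|_q\le330\,b^k\|\Delta^k\lambda\|_q,\qquad
\|\Delta^kP\mu\|_q\le1199\|\Delta^k\lambda\|_q,\qquad
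\|\mu\|_q\le3b^{-1/q}\|\lambda\|_q .
\]
\end{lemma}

\begin{proof}
Define
\[
e_m=b^{k-1}\sum_{|j-i_m|\le5b}|\Delta^k\lambda_j|,\qquad\mu_m=\max(\lambda_{i_m}-27e_m,0).
\]
Each window has at most $11b$ points and each point lies in at most $11$ windows. Hence $\|e\|_q\le11b^{k-1/q}\|\Delta^k\lambda\|_q$.

Fix $i$, put $\bar e=b^{k-1}\sum_{|j-i|\le3b}|\Delta^k\lambda_j|$, and consider only those $m$ with $w_{i-bm}\ne0$. For these, $\bar e\le e_m$. By the discrete Taylor formula there is an affine function $g$ with $g(i)=\lambda_i$ and $|\lambda_j-g(j)|\le3\bar e$ for $|j-i|\le3b$. Since $\lambda_{i\pm3b}\ge0$, the slope of $g$ is at most $(\lambda_i+3\bar e)/(3b)$ in absolute value. Consequently
\[
|\lambda_{i_m}-\lambda_i|\le\lambda_i/2+9\bar e/2 .
\]
If $\lambda_i\le15\bar e$, then $\lambda_{i_m}\le27e_m$, so all these $\mu_m$ vanish and $(P\mu)_i=0$. Otherwise $\lambda_{i_m}\ge3\bar e$, so $\mu_m\le\lambda_{i_m}-3\bar e\le g(i_m)$, and \eqref{repro} gives $(P\mu)_i\le g(i)=\lambda_i$. Thus $P\mu\le\lambda$.

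In both cases $\mu_m\ge g(i_m)-30e_m$, so $\lambda-P\mu\le30Pe$. As $\|Pe\|_q\le b^{1/q}\|e\|_q$, the first bound follows.

The $k$th difference of $m\mapsto\lambda_{i_m}$ is at most $e_m$ in absolute value, and $|\mu_m-\lambda_{i_m}|\le27e_m$. Hence $\|\Delta^k\mu\|_q\le109\|e\|_q$, and \eqref{refine} gives the second bound.

Finally, $P\mu\le\lambda$ implies $b\mu_m\le\sum_{|i-i_m|<3b/2}\lambda_i$. These windows have at most $3b$ points and overlap at most threefold, which gives the third bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cone}]
Let $D_j=h_j^{1/r}\min\{\|x^{(j)}-y\|_r:\Delta^ky\ge0\}$, so that $D_0=0$. Convex duality gives
\begin{equation}\label{dual}
D_j=h_j^{1/r}\max\{-\ip\lambda{\Delta^kx^{(j)}}:\ \lambda\ge0,\ \|\Delta^k\lambda\|_q\le1\},
\end{equation}
where $\lambda$ is indexed by $0,\dots,B^j-k-1$ and extended by zero.

Apply Lemma \ref{lem:spline} with $b=B^{j-j'}$ to any non-negative $\lambda$ with this index set. Since $P\mu\le\lambda$, the sequence $\mu$ is supported on the index set of level $j'$. By \eqref{refine}, \eqref{dual} and H\"older's inequality we obtain two bounds:
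\begin{equation}\label{two}
-h_j^{1/r}\ip{P\mu}{\Delta^kx^{(j)}}\le\min\big\{1199\|\Delta^k\lambda\|_qD_{j'},\ 3b^{-k}\|\lambda\|_qV_{j'}\big\}.
\end{equation}

First take $j'=j-1$ and $\lambda$ optimal in \eqref{dual}. The remainder $\lambda-P\mu$ is non-negative, so $D_j\le330B^kV_j+1199D_{j-1}$. Iterating,
\[
D_J\le330B^k\sum_{j\le J}1200^{J-j}V_j .
\]

Next let $\lambda^{(J)}$ be optimal in \eqref{dual} at level $K$. For $j=J,\dots,K-1$ in turn, apply the lemma to $\lambda^{(j)}$ with $b=B^{K-j}$, and call the non-negative remainder $\lambda^{(j+1)}$. By induction,
\[
\|\Delta^k\lambda^{(j)}\|_q\le1200^{j-J},\qquad
\|\lambda^{(j+1)}\|_q\le330B^{k(K-j)}1200^{j-J}.
\]
Use the first bound in \eqref{two} for the piece removed at $j=J$, the second for the later pieces, and H\"older's inequality for $\lambda^{(K)}$. This gives
\[
D_K\le1199D_J+B^k\sum_{j=J+1}^K1200^{j-J}V_j .
\]

It remains to pass to functions. Interpolate a vector linearly between cell midpoints, and extend linearly to the ends of $[0,1]$. This map sends $\{y:\Delta^ky\ge0\}$ into $\cM_k$, and the $L_r$ norm of the image of $y$ is at most $Ch_K^{1/r}\|y\|_r$. Since $f$ is Lipschitz, the image of $x^{(K)}$ is uniformly within $Ch_K$ of $f$. Hence $\Phi_k(f)\le C(D_K+h_K)$.
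\end{proof}

\subsection{Lemma \ref{lem:layers}}

\begin{proof}
A contrast function at level $j$ satisfies $\|u\|_2\le3h_j^{-1/2}$ and $|\ip gu|\le h_j^k\operatorname{ess\,sup}|g^{(k)}|$, the supremum being over the support of $u$. For $j\le J$ the first bound gives \eqref{layers} with $u_0=u$.

Let $l=j-J>0$. Choose nested intervals $I_0\supset\dots\supset I_{l-1}$ in $[0,1]$ that contain the support of $u$, with $|I_m|=3h_{J+m}$. Let $\Pi_m$ be the orthogonal projection onto polynomials of degree at most $p$ on $I_m$, extended by zero, and let $\Pi_l$ be the identity. Put
\[
u_0=\Pi_0u,\qquad u_m=(\Pi_m-\Pi_{m-1})u\quad(1\le m\le l).
\]

A polynomial $g$ of degree at most $p$ on an interval $I$ satisfies $\|g^{(k)}\|_\infty\le C|I|^{-k-1/2}\|g\|_2$. Hence $\|\Pi_mu\|_2\le Ch_j^kh_{J+m}^{-k-1/2}$, which also holds for $m=l$. As $k\le2$,
\[
n^{-1/2}\|u_m\|_2\le CA\ell^{-1/2}B^{-kl}B^{3m}.
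\]

For $m<l$ let $T$ be a Taylor polynomial of $f$ of degree $p$ on $I_m$. There $|f-T|\le C|I_m|^s$ and $|(f-T)^{(k)}|\le C|I_m|^{s-k}$. Applying the polynomial inequality to $\Pi_m(f-T)$ gives $|\ip{f-\Pi_mf}u|\le Ch_j^kh_{J+m}^{s-k}$. Therefore
\[
\sum_{m=1}^l2^m|\ip f{u_m}|\le CAB^{-kl}\sum_{m=1}^l(2B^{k-s})^m .
\]
For $k=0$ the right side is at most $CA$, because $B^s\ge4$. For $k\ge1$ it is at most $CA(2/B)^l\le CAB^{-l/2}$, because $s\ge k$.
\end{proof}

\subsection{Proposition \ref{prop:score}}

\begin{proof}
Write $\theta(z)=\ip f{u_z}$, so that $\theta(1)=\ip fu$. By \eqref{layers}, $|\theta(z)-\theta_0|\le a$ for $|z|\le2$. The argument of $Q$ in \eqref{score} is $\theta(z)+\zeta$, where $\zeta=n^{-1/2}\{W(u_z)+\ii W'(u_z)\}$. This is a centred complex Gaussian variable with $E\zeta^2=0$, so its law is rotation invariant. The mean value property gives $EQ\{\theta(z)+\zeta\}=Q\{\theta(z)\}$.

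Thus $E\widehat Q(u)$ is the sum of the Taylor coefficients of $z\mapsto Q\{\theta(z)\}$ up to order $N$. On $|z|=2$ this function is bounded by $Mn^{2\gamma}$. By Cauchy's estimate the remaining coefficients sum to at most $Mn^{2\gamma}2^{-N}\le Mn^{-\gamma}$ in absolute value.

On $|z|=\varepsilon$, \eqref{layers} gives $n^{-1/2}\|u_z\|_2\le a\ell^{-1/2}$. Hence $|\zeta|^2$ is exponentially distributed with mean at most $2a^2/\ell$. Using \eqref{growth} and $2\gamma\ell|\zeta|/a\le4\gamma^2\ell+\ell|\zeta|^2/(4a^2)$, we find
\[
E|Q\{\theta(z)+\zeta\}|^2\le M^2n^{4\gamma+4\gamma^2}E\exp\{\ell|\zeta|^2/(4a^2)\}\le2M^2n^{8\gamma}.
\]
Since $|\sum_{j\le N}z^{-j}|\le2\varepsilon^{-N}$ on the circle, Jensen's inequality gives $E\widehat Q(u)^2\le8\varepsilon^{-2N}M^2n^{8\gamma}$. This is the claim, with $C_0=8+10\log(2B^3)$.
\end{proof}

\subsection{Theorem \ref{thm:test} and Corollary \ref{cor}}

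\begin{proof}[Proof of the upper bound in Theorem \ref{thm:test}]
All probability bounds below are uniform over $f\in\cH$. There are at most $2Bn$ contrasts. By \eqref{layers}, with probability $1-O(1/n)$ every pilot is within $a_j$ of its mean. So if some contrast has $\ip f{u_0}<-3a_j$, rule (i) rejects with probability tending to one. This case does not occur under the null, where $\ip f{u_0}\ge\ip fu-a_j\ge-a_j$; for the same reason rule (i) rejects under the null with probability $O(1/n)$.

Suppose then that $\ip f{u_0}\ge-3a_j$ for every contrast. For complex $x$,
\[
|\mathrm{Im}\,x^{1/2}|^2=(|x|-\mathrm{Re}\,x)/2\le\mathrm{dist}\{x,[0,\infty)\}.
\]
Hence $|Q_j(\theta_0+y)|\le\exp\{(\gamma\ell/2)(3+|y|/a_j)^{1/2}\}$, and \eqref{growth} holds with $M=1$.

Each $\widehat Q_j(u)$ depends only on the data in the interval of Lemma \ref{lem:layers}. At a level $j\ge J/2$ it is therefore independent of all but a fraction $CH^{1/2}$ of the others. By Proposition \ref{prop:score} and the choice of $\gamma$, the average in rule (ii) has bias at most $n^{-\gamma}$ and variance at most $CH^{1/2}n^{C_0\gamma}=O(n^{-c})$. There are $O(\ell)$ levels. By Chebyshev's inequality, with probability tending to one every such average is within $1/2$ of the average of $Q_j(\ip fu)$.

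Under the null the latter is at most $1$ by \eqref{cos}, so the size tends to zero.

Now suppose that the test accepts on this event. At each level $j\ge J/2$ in use, the average of $Q_j(\ip fu)$ is at most $3$. Then \eqref{cos} with $\eta=4a_j/(\gamma\ell)^2$ gives $V_j\le Ca_j/\ell^2$. At levels $j<J/2$ we have $u=u_0$, so $V_j\le3a_j$. For $k=0$ it follows that $\Phi_0(f)\le CA/\ell^2+Cn^{-\min(s,1)}$. For $k\ge1$, Proposition \ref{prop:cone} and $1200\le B^{1/4}$ give
\[
\Phi_k(f)\le C\Big(\frac A{\ell^2}\sum_jB^{-|j-J|/4}+AH^{1/8}+\frac1n\Big).
\]
In either case $\Phi_k(f)\le C\epsilon_n$. Signals farther from the cone are thus rejected with probability tending to one.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:test}]
Let $\varphi\ge0$ be smooth, nonzero and supported in $(1/3,2/3)$, and put $\bar\varphi(t)=\{\varphi(t-1/3)+\varphi(t+1/3)\}/2$. The difference $\varphi-\bar\varphi$ has zero integral and zero first moment. It therefore equals $\psi^{(k)}$ for a smooth $\psi$ supported in $(0,1)$.

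Let $f_*$ be the $k$-fold integral from zero of $\kappa H^{s-k}\sum_i\bar\varphi(t/H-i)$, where $0\le i<1/H$. For $\xi_i\in[-1,1]$ put
\[
f_\xi=f_*+\kappa H^s\sum_i\xi_i\psi(t/H-i),
\]
so that
\[
f_\xi^{(k)}=\kappa H^{s-k}\sum_i\{\xi_i\varphi+(1-\xi_i)\bar\varphi\}(t/H-i).
\]
Derivatives of order $m$ are $O(\kappa H^{s-m})$ for $k\le m\le p+1$, and $O(\kappa)$ for $m<k$. Hence $f_\xi\in\cH$ for a small constant $\kappa$. If every $\xi_i\ge0$ then $f_\xi\in\cM_k$.

The function $(-1)^k\varphi^{(k)}(t/H-i)$ has a non-negative inner product with every $g\in\cM_k$. Its inner product with $f_\xi$ is $\kappa H^{s+1}\xi_i\|\varphi\|_2^2$. H\"older's inequality on each cell therefore gives
\[
\Phi_k(f_\xi)^r\ge cH^{sr+1}\sum_i(\xi_i)_-^r .
\]

Draw the $\xi_i$ independently from $\nu_0$ or from $\nu_1$ in Lemma \ref{lem:priors}(a), with $L=\lceil8\ell\rceil$. The first prior is supported on the null. Under the second, $\Phi_k(f_\xi)\ge cH^s/L^2\ge c\epsilon_n$ with probability tending to one.

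A sufficient statistic for $\xi$ consists of independent $N(\alpha\xi_i,1)$ variables, where $\alpha^2=\kappa^2\|\psi\|_2^2\,nH^{2s+1}\le\ell$ for small $\kappa$. Consider the two mixture densities of one such variable, relative to $N(0,1)$. By the Hermite expansion, their difference has squared $L_2$ norm $\cV(\varrho_0,\varrho_1)\le4e^{-L}$. Their total variation distance is thus at most $e^{-L/2}\le n^{-4}$. The two laws of the data are within $n^{-4}/H\to0$ in total variation, so $\mathcal R_n(c\epsilon_n)\to1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Take $n=d$, and regard $\theta$ as the vector of values of a step function on $d$ equal cells. Each cell average is then observed with unit variance, and \eqref{layers} holds with one layer and $a=2\ell^{1/2}$. The scores are independent, so their average has variance $O(d^{C_0\gamma-1})$. The upper bound above shows that the test detects $d^{-1/r}\|\theta_-\|_r\ge Ca/\ell^2$. For the lower bound, use the same priors with $\theta_i=\ell^{1/2}\xi_i$.
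\end{proof}

\subsection{Theorem \ref{thm:est}}

\begin{proof}[Proof of the lower bound]
Take $f_\xi=\kappa H^s\sum_i\xi_i\varphi(t/H-i)$, with the priors of Lemma \ref{lem:priors}(b) and $L=\lceil8\ell\rceil$. As before, $f_\xi\in\cH$ and the two laws of the data have vanishing total variation distance. Here
\[
\Psi(f_\xi)=\kappa\|\varphi\|_rH^s\Big\{H\sum_iG(\xi_i)\Big\}^{1/r}.
\]
The average in braces has standard deviation at most $H^{1/2}=o(L^{-r})$. By (b), the $r$th roots of its two means differ by at least $c/L$. Under the two priors, $\Psi(f_\xi)$ therefore concentrates within $o(A/\ell)$ of two values that are at least $cA/\ell$ apart. Any estimator has error at least $cA/\ell$ with probability at least $1/2-o(1)$ under one of the priors.
\end{proof}

\begin{proof}[Proof of the upper bound]
By adding and subtracting independent noise, form two independent copies of the model with $n/2$ in place of $n$. This affects only constants. Use the construction for $k=0$, with $a=a_K\asymp A$. Write $\theta_i$ for the average of $f$ on the $i$th cell of level $K$. On that cell $|f-\theta_i|\le Cn^{-\min(s,1)}=o(a/\ell)$.

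Let $\tilde f$ be the step function formed from the pilots of the first copy. With probability $1-O(1/n)$ we have $\|\tilde f-f\|_\infty\le3a$. We truncate the final estimate to $[0,R]$, so the complementary event is negligible. Condition on the first copy and suppose that this bound holds.

Let $S=\{|\tilde f|\le a\ell\}$. Let $F=\{|\tilde f|>a\ell\}$ when $\Psi(f)=\|f\|_r$, and $F=\{\tilde f<-a\ell\}$ when $\Psi(f)=\|f_-\|_r$. Outside $S$, $f$ has the sign of $\tilde f$, so
\[
\Psi(f)^r=\Psi(f1_S)^r+\|f1_F\|_r^r .
\]
By the triangle inequality in $\mathbb R^2$, it suffices to estimate each of $\Psi(f1_S)$ and $\|f1_F\|_r$ from the second copy with expected error $O(a/\ell)$.

\emph{The set $S$.} Fix an integer $m$ with $2m>r+1$. Let $U$ have density $g(x)$ proportional to $[\sin\{x/(2m)\}/x]^{2m}$. This function is entire, and $|g(x+\ii y)|\le Ce^{|y|}(1+|x|)^{-2m}$. With $\eta=2a/(\gamma\ell)$, define
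\[
Q(x)=\eta^{-1}\int G(v)\,g\{(v-x)/\eta\}\,dv .
\]
Then $Q$ is entire, $Q(x)=EG(x+\eta U)$ for real $x$, and $|Q(x+\ii y)|\le Ce^{|y|/\eta}(|x|+\eta)^r$. For cells in $S$ the pilot mean is at most $2a\ell$ in absolute value. Hence \eqref{growth} holds with $M=C(a\ell)^r$.

Let $\widehat Q_i$ be the score \eqref{score} for the $i$th cell. By Proposition \ref{prop:score} and the local dependence of the scores,
\[
E\Big|h_K\sum_{i\in S}\{\widehat Q_i-Q(\theta_i)\}\Big|\le C(a\ell)^rn^{-c}=o\{(a/\ell)^r\}.
\]
Since $G^{1/r}$ is $1$-Lipschitz, Minkowski's inequality shows that $\{h_K\sum_{i\in S}Q(\theta_i)\}^{1/r}$ is within $\eta(E|U|^r)^{1/r}+o(a/\ell)$ of $\Psi(f1_S)$. As $|x^{1/r}-y^{1/r}|\le|x-y|^{1/r}$ for $x,y\ge0$, the estimate $\max(h_K\sum_{i\in S}\widehat Q_i,0)^{1/r}$ has expected error $O(a/\ell)$.

\emph{The set $F$.} Assume that $F$ is not empty. Put $\rho=\|\tilde f1_F\|_r$ and
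\[
\lambda=\rho^{1-r}\,\mathrm{sign}(\tilde f)\,|\tilde f|^{r-1}1_F .
\]
Then $\|\lambda\|_q=1$, so $\ip\lambda f\le\|f1_F\|_r$. On $F$ we have $|f-\tilde f|\le3a\le3|\tilde f|/\ell$, and Taylor's formula gives
\[
|f|^r\le|\tilde f|^r+r\,\mathrm{sign}(\tilde f)\,|\tilde f|^{r-1}(f-\tilde f)+C|\tilde f|^{r-1}a/\ell .
\]
Integrating, and using $\int_F|\tilde f|^{r-1}\le\rho^{r-1}$,
\[
\|f1_F\|_r^r\le\rho^r+r\rho^{r-1}(\ip\lambda f-\rho+Ca/\ell).
\]
By convexity the left side is at least $\rho^r+r\rho^{r-1}(\|f1_F\|_r-\rho)$. Hence $\ip\lambda f$ is within $Ca/\ell$ of $\|f1_F\|_r$.

Let $\Pi$ be the orthogonal projection onto piecewise polynomials of degree at most $p$, on equal cells of length $h\asymp H\ell^{-1/s}$. Estimate $\ip\lambda f$ by $Y(\Pi\lambda)$. The bias is at most $\|f-\Pi f\|_\infty\le Ch^s\le Ca/\ell$. Such piecewise polynomials satisfy $\|v\|_r\le Ch^{-\max(1/2-1/r,0)}\|v\|_2$, so by duality $\|\Pi\lambda\|_2\le Ch^{-\max(1/2-1/r,0)}$. The standard deviation is therefore at most $C(nh)^{-1/2}h^{\min(1/r,1/2)}$. This is $o(a/\ell)$, because $(nh)^{-1/2}$ equals $a$ up to a power of $\ell$, while $h$ decreases polynomially in $n$.
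\end{proof}

\end{document}
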